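\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\gen}[1]{\langle #1 \rangle}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Z}{\mathcal{Z}}
\renewcommand{\O}{\mathcal{O}}
\renewcommand{\H}{\mathcal{H}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Sec}{\operatorname{Sec}}
\newcommand{\Gal}{\operatorname{Gal}}

\begin{document}

\title[Covers of the line and the $Z_p^*$-theorem]{Covers of the projective
line and a classification-free proof of the $Z_p^*$-theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

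\begin{abstract}
Let $x$ be an element of a Sylow $p$-subgroup $S$ of a finite group $G$ that is
conjugate to no other element of $S$. The $Z_p^*$-theorem asserts that $x$ is
central modulo $O_{p'}(G)$. G.~Glauberman proved this for $p=2$ in 1966 by
means of block theory. For odd primes it has been known only as a consequence
of the classification of finite simple groups. We give a proof for all primes
that uses neither the classification nor representation theory. In place of
the fact that two involutions generate a dihedral group, we use the $p$-adic
geometry of a Galois cover of the projective line branched at three points. We
deduce classification-free proofs that, for odd $p$, the center of
$G/O_{p'}(G)$ is determined in the normalizer of the Thompson subgroup, and
that when $O_{p'}(G)=1$ a $p$-automorphism centralizing $S$ is inner.
\end{abstract}

\maketitle

\section{Introduction}

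Fix a prime $p$, a finite group $G$, and a Sylow $p$-subgroup $S$ of $G$. An
element $x\in S$ is \emph{isolated}, or \emph{weakly closed} in $S$, if no
other element of $S$ is conjugate to it in $G$. Since $S$ embeds in
$G/O_{p'}(G)$, any element of $S$ that becomes central in this quotient is
isolated. The $Z_p^*$-theorem is the converse. It says that the center of
$G/O_{p'}(G)$ can be read off from the fusion in $S$, and it produces normal
subgroups in situations where transfer gives no information.

For $p=2$, the case of a generalized quaternion Sylow subgroup is the theorem of
Brauer and Suzuki \cite{BS59}, and the general case is Glauberman's
$Z^*$-theorem \cite{Gla66}. Both are proved with characters, and both rest on
the fact that two involutions generate a dihedral group, which gives control
over the $2$-part of their product. Nothing of this kind is available for two
elements of odd prime order. The odd analogue was eventually verified by
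inspection of the finite simple groups; see Artemovich \cite{Art88} and
Guralnick and Robinson \cite{GR93}. It has been a long-standing problem to
prove it without the classification. Reformulations and partial results were
given by Brou\'e \cite{Bro83}, Robinson \cite{Rob90}, and Rowley \cite{Row81},
among others, and Waldecker \cite{Wal13} has studied the case $p=2$ by local
methods.

The same problem appears in the theory of linking systems. Let $\F=\F_S(G)$ be
the fusion system of $G$, and let $\Z_\F$ be the functor on its centric orbit
category $\O(\F^c)$ that takes a subgroup to its center. By work of Chermak
\cite{Che13} and Oliver \cite{Oli13}, the groups
$\varprojlim^k_{\O(\F^c)}\Z_\F$ vanish for $k\geq 2$, and also for $k=1$ when
$p$ is odd. Glauberman and Lynd \cite{GL16} freed this result from the
classification by an argument on control of fixed points. The remaining group
$\varprojlim^0_{\O(\F^c)}\Z_\F$ is the group of isolated elements of $S$, and
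its identification with $Z(G/O_{p'}(G))$ is exactly the $Z_p^*$-theorem.

In this paper we prove the $Z_p^*$-theorem, for all primes at once, without the
classification. The proof uses no characters or modules, and it does not use
the Odd Order Theorem. In particular, it also gives character-free proofs of
the Brauer--Suzuki theorem and of the $Z^*$-theorem.

\begin{theorem}[The $Z_p^*$-theorem]\label{T:main}
Let $p$ be a prime, $G$ a finite group, and $x$ an isolated $p$-element of $G$.
Then the image of $x$ in $G/O_{p'}(G)$ is central.
\end{theorem}
\begin{proof}
This is Proposition~\ref{P:orderp} when $x$ has order $p$, and the general case
is deduced from it in Proposition~\ref{P:general}.
\end{proof}

We give two consequences. Like Theorem~\ref{T:main}, they were previously
available for odd primes only through the classification. Here $J(S)$ is the
subgroup generated by the abelian subgroups of $S$ of largest order.

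\begin{theorem}\label{T:center}
Let $G$ be a finite group, $S$ a Sylow $p$-subgroup of $G$, and $\F=\F_S(G)$.
Then
\begin{enumerate}
\item[(a)] $\varprojlim^0_{\O(\F^c)}\Z_\F\cong Z(G/O_{p'}(G))$; and
\item[(b)] if $p$ is odd, the quotient map takes $S\cap Z(N_G(J(S)))$
isomorphically onto $Z(G/O_{p'}(G))$.
\end{enumerate}
\end{theorem}

\begin{theorem}[cf.\ Gross \cite{Gro82}]\label{T:aut}
Let $p$ be odd, let $G$ be a finite group with $O_{p'}(G)=1$, and let $S$ be a
Sylow $p$-subgroup of $G$. Then each automorphism of $G$ of $p$-power order
that centralizes $S$ is conjugation by an element of $Z(S)$.
\end{theorem}

Both are proved in Section~\ref{S:counting}. Theorem~\ref{T:center}(a) and
\cite[Theorem~1.1]{GL16} together determine all the limits of $\Z_\F$ at odd
primes, with no appeal to the classification.

Our substitute for dihedral groups is the following statement, from which
Theorem~\ref{T:main} follows by a short counting argument.

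\begin{theorem}\label{T:product}
Let $G$ be a finite group, $a$ an isolated element of order $p$, and $b$ an
element of order prime to $p$. Then the $p$-part of $ab$ is conjugate to $a$.
\end{theorem}

To explain the proof, consider a $G$-cover of the projective line with branch
cycles $a$, $b$, $(ab)^{-1}$ at $0$, $1$, $\infty$, and view it over a $p$-adic
field. If $a$ were central, we could twist by the Kummer cover $w^p=z$ and so
remove the branching at $0$. As $a$ is only known to be isolated, there is no
such global twist. However, the decomposition group at a Gauss point normalizes
the inertia group there, which is a $p$-group. So whenever the inertia group
contains a conjugate of $a$, the decomposition group centralizes that conjugate,
and the twist exists in a neighborhood of the point. We apply this at a single
point, the first one along the path from $0$ to $\infty$ at which the cover
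ceases to resemble the Kummer cover. The radius of the discs over which a cover
splits obeys a maximum principle. We show that the twisted cover would violate
this principle, so that there is no such point. The resemblance then persists
to $\infty$, and this is the assertion of Theorem~\ref{T:product}.

The analytic tools are well known. Radii of convergence of algebraic functions
were studied by Dwork and Robba \cite{DR79}. Their convexity and continuity
belong to the theory of $p$-adic differential equations
\cite{CD94,Bal10,Ked10}. Lemma~\ref{L:slopes} is a weak form of Raynaud's
vanishing cycles formula \cite{Ray99}, which was developed further by Wewers
\cite{Wew03} and Obus \cite{Obu12}. The operator used in
Lemma~\ref{L:monodromy} is the one by which Christol and Dwork construct
Frobenius antecedents \cite{CD94}. What we add is the local twist by an isolated
element and its use in finite group theory. We prove the facts about radii that
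we need, so that the outside results used for Theorem~\ref{T:main} are Riemann's
existence theorem and textbook facts about valued fields and affinoid algebras.

The paper is organized as follows. Section~\ref{S:radii} defines the radius of a
cover and lists its properties. In Section~\ref{S:three} we construct the
three-point cover and prove two lemmas that hold for any element $a$ of order
$p$. Isolation enters in Section~\ref{S:twist}, where
Theorem~\ref{T:product} is proved. Section~\ref{S:counting} contains the
counting argument and the applications. The proofs of two propositions from
Section~\ref{S:radii} are given in Appendix~\ref{A:radii}, and some elementary
facts about isolated elements are collected in Appendix~\ref{A:groups}.

\subsection*{Notation}
We write $x^g=g^{-1}xg$. The $p$-part of a group element $g$ is $g_p$, and
$G_{p'}$ is the set of elements of $G$ of order prime to $p$. By Sylow's
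theorem, a $p$-element $x$ is isolated in $G$ if and only if no $p$-subgroup of
$G$ contains two distinct conjugates of $x$, and we use the definition in this
form. Groups act on curves on the left. Covers are not assumed to be connected.

\section{Covers and their radii}\label{S:radii}

In this section we fix the analytic language. For background on analytic
functions on the line we refer to \cite[Chapter~2]{FvdP04}.

Let $K$ be an algebraically closed field of characteristic $0$ that is complete
for a non-archimedean absolute value with $|p|=1/p$ and
$|K^\times|=\mathbb{R}_{>0}$. Let $\Omega$ be a complete, algebraically closed
extension of $K$ whose residue field is larger than that of $K$. For
$t\in\Omega$ and $\lambda>0$, write $\Delta(t,\lambda)$ for the open disc
$|z-t|<\lambda$ over $\Omega$. Set
\[
\omega=p^{-1/(p-1)},
\]
so that $|\zeta-1|=\omega$ for each primitive $p$-th root of unity $\zeta$.

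For $\alpha\in K$ and $r>0$, the \emph{Gauss point} $\xi=\xi(\alpha,r)$ is the
absolute value on $K(z)$ that extends the one on $K$ and satisfies
\[
|z-\alpha'|_\xi=\max\{r,|\alpha-\alpha'|\}\qquad\text{for all }\alpha'\in K.
\]
We set $r(\xi)=r$. A \emph{generic point} for $\xi$ is an element $t\in\Omega$
such that $|h(t)|=|h|_\xi$ for all $h\in K(z)$. One is given by
$\alpha+\varpi\tau$, where $\varpi\in K$ has absolute value $r$, and $\tau$ has
absolute value $1$ and transcendental residue. If $t$ is generic for $\xi$, then
so is every element of $\Delta(t,r)$.

A \emph{region} $U$ is obtained from a closed disc $|z|\leq r_0$ by removing
finitely many disjoint open subdiscs $|z-\alpha_i|<r_i$ with $\alpha_i\in K$.
Its \emph{boundary points} are $\xi(0,r_0)$ and the $\xi(\alpha_i,r_i)$. A Gauss
point lies in $U$ if its generic points satisfy the inequalities defining $U$.
The ring $\O(U)$ of analytic functions is the completion, for the supremum norm,
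of the ring of rational functions without poles in $U$. It is a principal ideal
domain, each Gauss point of $U$ extends to an absolute value on it, and the
supremum norm is the maximum of the absolute values at the boundary points.

A \emph{cover} $Y$ of $U$ is the space defined by a finite \'etale
$\O(U)$-algebra $B$. The derivation $d/dz$ extends uniquely to $B$, and we write
$\partial^{[n]}=(d/dz)^n/n!$. Let $\xi\in U$ have generic point $t$, and let
$f\in B$ have characteristic polynomial $X^d+c_1X^{d-1}+\dots+c_d$ over $\O(U)$.
Set
\begin{equation}\label{E:norm}
|f|_\xi=\max_y|f(y)|=\max_i|c_i|_\xi^{1/i},
\end{equation}
where $y$ runs over the $\Omega$-points of $Y$ above $t$. The supremum norm on
$B$ is the maximum of the $|f|_\xi$ over the boundary points $\xi$ of $U$, and
$B$ is complete for this norm \cite[6.2.4]{BGR84}.

For a finite group $\Gamma$, a \emph{$\Gamma$-cover} is a cover with an action
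of $\Gamma$ that is simply transitive on each geometric fiber. A cover
\emph{splits} over a disc $\Delta$ if its restriction to $\Delta$ is a disjoint
union of copies of $\Delta$, called \emph{sheets}. The \emph{monodromy groups}
of a $\Gamma$-cover $Y$ over $\Delta$ are the stabilizers of the connected
components of its restriction to $\Delta$. They form one conjugacy class of
subgroups of $\Gamma$. If $N$ is normal in $\Gamma$, then $Y/N$ splits over
$\Delta$ if and only if they are contained in $N$.

\begin{definition}\label{D:radius}
Let $Y$ be a cover of $U$, and let $t$ be a generic point for $\xi\in U$. The
\emph{radius} $R_Y(\xi)$ is the largest $\lambda\leq r(\xi)$ such that $Y$
splits over $\Delta(t,\lambda)$. We set $\rho_Y(\xi)=-\log R_Y(\xi)$.
\end{definition}

The next lemma shows that the radius is well defined and independent of $t$. It
is plainly unchanged when $U$ is replaced by a smaller region containing $\xi$.

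\begin{lemma}\label{L:taylor}
Let $Y$ be a cover of $U$ with algebra $B$, and let $f_1,\dots,f_m$ be nonzero
generators of $B$ as an $\O(U)$-module. For $\xi\in U$, set
\[
\rho^\infty(\xi)=\max_j\ \limsup_{n\to\infty}\frac1n\log|\partial^{[n]}f_j|_\xi.
\]
Then
\begin{enumerate}
\item[(a)] $\rho_Y(\xi)=\max\{-\log r(\xi),\rho^\infty(\xi)\}$; and
\item[(b)] $|\partial^{[n]}f|_\xi\leq|f|_\xi\,R_Y(\xi)^{-n}$ for all $f\in B$
and $n\geq0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Since $B$ is \'etale, each point $y$ above $t$ lies on a unique formal section.
This section is given by the Taylor series
\[
f\longmapsto\sum_{n\geq0}(\partial^{[n]}f)(y)\,(z-t)^n,
\]
and it converges on some disc by the implicit function theorem. For
$\lambda\leq r(\xi)$, the cover splits over $\Delta(t,\lambda)$ exactly when
these series converge there for all $y$ and for $f=f_1,\dots,f_m$. This gives
(a). Each value taken on $\Delta(t,R_Y(\xi))$ by the Taylor series of an element
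$f\in B$ is a value of $f$ above some generic point for $\xi$. It is therefore
bounded by $|f|_\xi$, and (b) is Cauchy's estimate.
\end{proof}

Let $\xi=\xi(0,r)$. The \emph{directions} at $\xi$ are the open discs
$|z-\alpha|<r$ with $\alpha\in K$ and $|\alpha|\leq r$, together with one
further direction $\infty$. We name a finite direction by any one of its points
$\alpha$. For $\eps\geq0$, set
\[
\xi_\alpha(\eps)=\xi(\alpha,re^{-\eps})\qquad\text{and}\qquad
\xi_\infty(\eps)=\xi(0,re^{\eps}).
\]
The \emph{slope} $d_v\rho(\xi)$ of a function $\rho$ in the direction $v$ is the
right-hand derivative of $\eps\mapsto\rho(\xi_v(\eps))$ at $\eps=0$. It does not
depend on the point used to name $v$. A \emph{standard neighborhood} of $\xi$ is
a region $U$ of the form
\[
|z|\leq re^{\eps_0},\qquad |z-\alpha_i|\geq re^{-\eps_0}\quad(0\leq i\leq k),
\]
where $\eps_0>0$ and $\alpha_0=0,\alpha_1,\dots,\alpha_k$ name distinct
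directions. We set $\Sigma(U)=\{\infty,\alpha_0,\dots,\alpha_k\}$. Any finite
subset of $K$ is avoided by some standard neighborhood of $\xi$.

The following two propositions are proved in Appendix~\ref{A:radii}. Part (a) of
the first shows that the slopes of $\rho_Y$ exist in $[-\infty,\infty)$.

\begin{proposition}\label{P:convex}
Let $Y$ be a cover of a region $U$.
\begin{enumerate}
\item[(a)] If $U$ contains the annulus $r_1<|z-\alpha|<r_2$, then
$s\mapsto\rho_Y(\xi(\alpha,e^s))$ is convex and continuous on the closed
interval $[\log r_1,\log r_2]$.
\item[(b)] If $U$ contains the disc $|z-\alpha|<r$ and $0<r'\leq r$, then
\[
R_Y(\xi(\alpha,r'))\geq\min\{r',R_Y(\xi(\alpha,r))\}.
\]
\item[(c)] If $U$ is a standard neighborhood of $\xi$ and $R_Y(\xi)<r(\xi)$,
then
\[
\sum_{v\in\Sigma(U)}d_v\rho_Y(\xi)\geq0.
\]
\end{enumerate}
\end{proposition}

\begin{proposition}\label{P:decomp}
Let $Y$ be a $\Gamma$-cover of a standard neighborhood of $\xi=\xi(0,r)$. Then
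there are a smaller standard neighborhood $U$ of $\xi$, a subgroup
$D\leq\Gamma$, a normal $p$-subgroup $I$ of $D$, and a $D$-cover $Y_0$ of $U$,
such that
\begin{enumerate}
\item[(a)] the restriction of $Y$ to $U$ is the disjoint union of the translates
$gY_0$ for $gD\in\Gamma/D$; and
\item[(b)] $R_{Y_0/I}(\xi)=r$.
\end{enumerate}
\end{proposition}

We close the section with the case of Kummer covers.

\begin{lemma}\label{L:kummer}
\begin{enumerate}
\item[(a)] The cover $u^n=z-\alpha$ has radius $\kappa_nr$ at $\xi(\alpha,r)$,
where $\kappa_n$ depends only on $n$. Moreover $\kappa_n=1$ if $p\nmid n$, and
$\kappa_p=\omega^p$.
\item[(b)] If $t$ is generic for $\xi(0,\beta)$, then $t^p$ is generic for
$\xi(0,\beta^p)$. If $\omega\beta<\lambda\leq\beta$, then the full preimage of
$\Delta(t^p,\lambda^p)$ under $w\mapsto w^p$ is $\Delta(t,\lambda)$.
\end{enumerate}
\end{lemma}
\begin{proof}
In (a), $\kappa_n$ is the smaller of $1$ and the radius of convergence of
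$(1+X)^{1/n}$. If $p\nmid n$, the coefficients of this series are $p$-adic
integers. If $n=p$, the $k$-th coefficient has absolute value $p^k/|k!|$, and
the radius of convergence is $\omega/p=\omega^p$.

For (b), let $\zeta$ be a primitive $p$-th root of unity, and use
$w^p-t^p=\prod_i(w-\zeta^it)$. Taking $w\in K$ gives the first statement. For
the second, note that $|t-\zeta^it|\leq\omega\beta<\lambda$. So if
$|w-t|<\lambda$, every factor has absolute value less than $\lambda$, and
otherwise every factor has absolute value $|w-t|\geq\lambda$.
\end{proof}

\section{Three-point covers}\label{S:three}

Throughout this section and the next, we fix a finite group $G$, an element
$a\in G$ of order $p$, and an element $b\in G_{p'}$. We do not yet assume that
$a$ is isolated. Let $\gen{\zeta}$ be a group of order $p$, and set
\[
c=(ab)^{-1},\qquad\Gamma=G\times\gen{\zeta},\qquad\gamma=a\zeta.
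\]
Then $\gamma\cdot b\cdot c\zeta^{-1}=1$. By Riemann's existence theorem
\cite[Expos\'es~XII and~XIII]{SGA1}, there is a smooth projective curve $Y$ over
$\overline{\mathbb{Q}}$, possibly disconnected, with an action of $\Gamma$ and a
quotient map $Y\to Y/\Gamma=\PP^1$, such that $\Gamma$ acts freely away from the
fibers over $0$, $1$, $\infty$, and such that the stabilizers of the points in
those fibers are the conjugates of
\[
\gen{\gamma},\qquad\gen{b},\qquad\gen{c\zeta^{-1}},
\]
respectively. We extend scalars to $K$ and write $z$ for the coordinate on
$\PP^1$.

The quotient $W=Y/G$ is a cyclic cover of degree $p$ branched exactly at $0$ and
$\infty$. It is therefore a projective line with a coordinate $w$ such that
$w^p=z$. We identify $\zeta$ with the primitive $p$-th root of unity by which it
multiplies $w$. Since $\gen{\gamma}\cap G=1$, the map $Y\to W$ is a $G$-cover
away from $\infty$ and the $p$-th roots of unity. In particular it is
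unbranched at $w=0$.

We regard $Y$ as a cover in both ways. Write $R$ and $\rho$ for the functions of
Definition~\ref{D:radius} attached to the $\Gamma$-cover $Y$ of the $z$-line.
Write $R_W(\beta)$ for the radius of the $G$-cover $Y\to W$ at the Gauss point
$\xi(0,\beta)$ of the $w$-line.

Near a point of $Y$ with ramification index $n$, a local coordinate on the base
is the $n$-th power of a local parameter times a unit, and the unit has an
$n$-th root on a small disc. Hence, for either of the two covers,
\begin{equation}\label{E:local}
\parbox[t]{0.85\linewidth}{over a small enough punctured disc about a point of
the base, $Y$ is a disjoint union of Kummer covers $u^n=z'$, where $z'$ is the
standard local coordinate and $n$ is the ramification index. Their stabilizers
are the stabilizers of the points above the center of the disc.}
\end{equation}

The first lemma is where we use that $b$ has order prime to $p$.

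\begin{lemma}\label{L:slopes}
Let $0<r\leq1$, and let $U$ be a standard neighborhood of $\xi=\xi(0,r)$ that
does not contain $z=1$. Then
\[
\sum_{v\in\Sigma(U)-\{0\}}d_v\rho(\xi)<0.
\]
\end{lemma}
\begin{proof}
Since $W$ is a quotient of $Y$, Lemma~\ref{L:kummer}(a) gives
\begin{equation}\label{E:wild}
R(\xi(0,r'))\leq\omega^pr'<r'\qquad\text{for all }r'>0.
\end{equation}
If $v$ is a finite direction at $\xi$ containing neither $0$ nor $1$, then $Y$
is unbranched over $v$. By \eqref{E:wild} and Proposition~\ref{P:convex}(b), we
have $R(\xi_v(\eps))\geq R(\xi)$ for small $\eps$, and so
\begin{equation}\label{E:other}
d_v\rho(\xi)\leq0.
\end{equation}

Now let $\eta=\xi(0,1)$. The function $\eps\mapsto\rho(\eta_\infty(\eps))+\eps$
is convex on $[0,\infty)$ by Proposition~\ref{P:convex}(a). It is constant for
large $\eps$ by \eqref{E:local} and Lemma~\ref{L:kummer}(a). Hence it is
nonincreasing, and
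\begin{equation}\label{E:infty}
d_\infty\rho(\eta)\leq-1.
\end{equation}
Similarly, $\eps\mapsto\rho(\eta_1(\eps))-\eps$ is convex on $[0,\infty)$. It is
positive at $\eps=0$ by \eqref{E:wild}. As the ramification index over $z=1$ is
prime to $p$, it is zero for large $\eps$. Its derivative at $0$ is therefore
negative, that is,
\begin{equation}\label{E:one}
d_1\rho(\eta)<1.
\end{equation}
If $r=1$, then the direction $1$ belongs to $\Sigma(U)$, and the lemma follows
from \eqref{E:other}, \eqref{E:infty}, and \eqref{E:one}.

Suppose that $r<1$. Apply Proposition~\ref{P:convex}(c) to a standard
neighborhood of $\eta$ with set of directions $\{0,1,\infty\}$. By
\eqref{E:infty} and \eqref{E:one}, we obtain $d_0\rho(\eta)>0$. Thus the convex
function $s\mapsto\rho(\xi(0,e^s))$ on $(-\infty,0]$ has negative left-hand
derivative at $0$, and so it has negative right-hand derivative at $\log r$.
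This says that $d_\infty\rho(\xi)<0$. No finite direction at $\xi$ contains $1$,
so \eqref{E:other} completes the proof.
\end{proof}

The second lemma says that, as long as $Y\to W$ splits over discs large enough
to be stable under $\zeta$, the monodromy over their images is the same as the
monodromy about $z=0$.

\begin{lemma}\label{L:monodromy}
Let $\beta>0$, and assume that $R_W(\beta')>\omega\beta'$ for all
$\beta'\leq\beta$. Let $t$ be generic for the Gauss point $\xi(0,\beta)$ of the
$w$-line, and let $\omega\beta<\lambda\leq R_W(\beta)$. Then each monodromy
group of the $\Gamma$-cover $Y$ over the disc $\Delta(t^p,\lambda^p)$ of the
$z$-line is generated by a conjugate of $\gamma$.
\end{lemma}
\begin{proof}
Let $V$ be the region of the $w$-line defined by $|w|\leq\beta$ if $\beta<1$,
and by $|w|\leq\beta$ and $|w-1|\geq1$ if $\beta\geq1$. Then $V$ contains $0$,
is stable under multiplication by $\zeta$, and contains no branch point of
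$Y\to W$. Its boundary points have the form $\xi(0,\beta')$ with
$\beta'\in\{\beta,\min\{\beta,1\}\}$. Let $Y_V$ be the restriction of $Y$ to
$V$, and let $B$ be its algebra. For $f\in B$, set
\begin{equation}\label{E:T}
T^*f=\sum_{n\geq0}(\zeta-1)^nw^n\,\partial^{[n]}f,
\end{equation}
where the derivatives are taken with respect to $w$. By
Lemma~\ref{L:taylor}(b), at the boundary point $\xi'=\xi(0,\beta')$ the $n$-th
term has norm at most
\[
\left(\frac{\omega\beta'}{R_W(\beta')}\right)^n|f|_{\xi'}.
\]
So the series converges in $B$, and $T^*$ does not increase the supremum norm.
By the Leibniz rule, $T^*$ is a $K$-algebra homomorphism. It sends $w$ to
$\zeta w$, and hence sends each $h(w)\in\O(V)$ to $h(\zeta w)$. Thus it defines
a morphism $T\colon Y_V\to Y_V$ lying over $w\mapsto\zeta w$.

The element $\zeta\in\Gamma$ also acts on $Y_V$ by a morphism lying over
$w\mapsto\zeta w$. Since $Y_V\to V$ is a $G$-cover, it follows that on each
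connected component of $Y_V$ the morphism $T$ agrees with $g\zeta$ for some
$g\in G$. The component maps onto $V$, so it contains a point above $w=0$. That
point is fixed by $T$, by \eqref{E:T}. Therefore $g\zeta$ lies in a conjugate of
$\gen{\gamma}$. Comparing the images in $\gen{\zeta}$, we see that $g\zeta$ is a
conjugate of $\gamma$.

By Lemma~\ref{L:kummer}(b), the preimage of $\Delta(t^p,\lambda^p)$ in $W$ is
$\Delta(t,\lambda)$, and $Y\to W$ splits over this disc. So the connected
components of $Y$ over $\Delta(t^p,\lambda^p)$ are the sheets over
$\Delta(t,\lambda)$. They are permuted simply transitively by $G$, and hence
each has stabilizer of order $p$ in $\Gamma$. Fix a sheet, and let $y$ be its
point above $t$. By \eqref{E:T}, $T(y)$ is obtained by evaluating the Taylor
series at $y$ at the point $\zeta t$ of $\Delta(t,\lambda)$. Thus $T(y)$ lies on
the same sheet as $y$. Since $T(y)=\gamma'y$ for some conjugate $\gamma'$ of
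$\gamma$, the stabilizer of the sheet is $\gen{\gamma'}$.
\end{proof}

\section{Twisting by an isolated element}\label{S:twist}

We keep the notation of Section~\ref{S:three}, and we now assume that $a$ is
isolated in $G$. The conjugates of $\gamma$ are the elements $a^g\zeta$, so
$\gamma$ is isolated in $\Gamma$. The goal of this section is to show that the
hypothesis of Lemma~\ref{L:monodromy} then holds for every $\beta$, and to
deduce Theorem~\ref{T:product}.

\begin{proposition}\label{P:key}
For all $\beta>0$, we have $R_W(\beta)>\omega\beta$.
\end{proposition}
\begin{proof}
Suppose not. The finite branch points of $Y\to W$ have absolute value $1$. By
Proposition~\ref{P:convex}(a), the function $s\mapsto s-\log R_W(e^s)$ is
therefore continuous on $\mathbb{R}$ and convex on $[0,\infty)$. By
\eqref{E:local} and Lemma~\ref{L:kummer}(a), it is zero for $s\ll0$ and constant
for $s\gg0$. In particular, it is nonincreasing on $[0,\infty)$. Hence there is
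a least $\beta_1$ with $R_W(\beta_1)\leq\omega\beta_1$, and
\begin{equation}\label{E:beta1}
\beta_1\leq1\qquad\text{and}\qquad R_W(\beta_1)=\omega\beta_1.
\end{equation}
Set $r_1=\beta_1^p$ and $\lambda_1=\omega^pr_1$, and let $\xi$ be the Gauss
point $\xi(0,r_1)$ of the $z$-line. In Step~1 we find the monodromy just inside
$\xi$. In Step~2 we construct the twisted cover near $\xi$, and in Step~3 we
compare its radius with that of $Y$. The contradiction is reached in Step~4.

\smallskip\noindent
\textbf{Step 1:} For each $\beta$ with $\omega\beta_1\leq\beta<\beta_1$, choose
a generic point $t_\beta$ for the Gauss point $\xi(0,\beta)$ of the $w$-line,
and set $\Delta_\beta=\Delta(t_\beta^p,\lambda_1)$. The cover $Y\to W$ is
unbranched over the disc $|w|<\beta_1$. So by Proposition~\ref{P:convex}(b) and
\eqref{E:beta1},
\[
R_W(\beta)\geq\omega\beta_1>\omega\beta.
\]
By the minimality of $\beta_1$, Lemma~\ref{L:monodromy} applies with
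$\lambda=\omega\beta_1$. It shows that
\begin{equation}\label{E:inside}
\parbox[t]{0.85\linewidth}{each monodromy group of $Y$ over $\Delta_\beta$ is
generated by a conjugate of $\gamma$.}
\end{equation}

\smallskip\noindent
\textbf{Step 2:} Apply Proposition~\ref{P:decomp} to the $\Gamma$-cover $Y$ at
$\xi$, starting from a standard neighborhood that does not contain $z=1$. Let
$U$, $D$, $I$, and $Y_0$ be as given there. By Proposition~\ref{P:decomp}(a),
the monodromy groups of $Y_0$ over a disc in $U$ are among those of $Y$.

We have $R_{Y_0/I}(\xi)=r_1>\lambda_1$. By continuity
(Proposition~\ref{P:convex}(a)), for all $\beta<\beta_1$ close enough to
$\beta_1$, the point $\xi(0,\beta^p)$ lies in $U$ and $Y_0/I$ splits over
$\Delta_\beta$. For such $\beta$, the monodromy groups of $Y_0$ over
$\Delta_\beta$ lie in $I$. By \eqref{E:inside}, $I$ contains a conjugate
$\gamma_0$ of $\gamma$.

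Since $I$ is a $p$-group and $\gamma$ is isolated, $\gamma_0$ is the \emph{only}
conjugate of $\gamma$ in $I$. As $I$ is normal in $D$, it follows that
$\gamma_0\in Z(D)$. It also follows that, for $\beta$ as above, every monodromy
group of $Y_0$ over $\Delta_\beta$ is equal to $\gen{\gamma_0}$. Set
\[
Y^\natural=Y_0/\gen{\gamma_0}.
\]
This is a $D/\gen{\gamma_0}$-cover of $U$, and it splits over these discs
$\Delta_\beta$. Writing $R^\natural$ and $\rho^\natural$ for its radius
functions, we have shown that
\begin{equation}\label{E:left}
R^\natural(\xi(0,r))\geq\lambda_1\qquad\text{for all $r<r_1$ close enough to
$r_1$.}
\end{equation}

\smallskip\noindent
\textbf{Step 3:} Let $t$ be generic for the Gauss point $\xi(0,\beta_1)$ of the
$w$-line, so that $t^p$ is generic for $\xi$. We claim that
\begin{equation}\label{E:atxi}
R^\natural(\xi)\leq\lambda_1.
\end{equation}
Otherwise $Y^\natural$ splits over $\Delta(t^p,\lambda^p)$ for some $\lambda$
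with $\omega\beta_1<\lambda\leq\beta_1$. The monodromy groups of $Y$ over this
disc are then conjugate to subgroups of $\gen{\gamma_0}$, and so they meet $G$
trivially. By Lemma~\ref{L:kummer}(b), their intersections with $G$ are the
monodromy groups of $Y\to W$ over $\Delta(t,\lambda)$. Hence
$R_W(\beta_1)\geq\lambda$, contrary to \eqref{E:beta1}. This proves
\eqref{E:atxi}.

By \eqref{E:atxi} and Lemma~\ref{L:kummer}(a), both $Y^\natural$ and $W=Y/G$
split over $\Delta(t^p,R^\natural(\xi))$. The monodromy groups of $Y_0$ over
that disc therefore lie in $\gen{\gamma_0}\cap G=1$. So
$R(\xi)\geq R^\natural(\xi)$. On the other hand, $Y^\natural$ splits over every
disc in $U$ over which $Y$ splits. Thus
\begin{equation}\label{E:compare}
\rho^\natural\leq\rho\ \text{ on $U$,}\qquad\text{and}\qquad
\rho^\natural(\xi)=\rho(\xi).
\end{equation}

\smallskip\noindent
\textbf{Step 4:} By \eqref{E:left} and \eqref{E:atxi}, we have
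$d_0\rho^\natural(\xi)\leq0$. By \eqref{E:compare}, we have
$d_v\rho^\natural(\xi)\leq d_v\rho(\xi)$ for each $v\in\Sigma(U)$. Since
$R^\natural(\xi)\leq\lambda_1<r_1$, Proposition~\ref{P:convex}(c) applies to
$Y^\natural$, and it gives
\[
0\leq\sum_{v\in\Sigma(U)}d_v\rho^\natural(\xi)
\leq\sum_{v\in\Sigma(U)-\{0\}}d_v\rho(\xi).
\]
As $r_1\leq1$, this contradicts Lemma~\ref{L:slopes}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:product}]
Take $\beta$ large, and let $t$ be generic for the Gauss point $\xi(0,\beta)$ of
the $w$-line. By Proposition~\ref{P:key} and Lemma~\ref{L:monodromy}, the
monodromy groups of $Y$ over $\Delta=\Delta(t^p,R_W(\beta)^p)$ are generated by
conjugates of $\gamma$. For large enough $\beta$, the disc $\Delta$ lies in the
punctured disc about $z=\infty$ given by \eqref{E:local}. So one of these
monodromy groups is contained in $\gen{c\zeta^{-1}}$. Hence there is a conjugate
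$a'$ of $a$ such that $a'\zeta$ lies in the Sylow $p$-subgroup
$\gen{c_p\zeta^{-1}}$ of $\gen{c\zeta^{-1}}$.

Write $a'\zeta=(c_p\zeta^{-1})^k$. Then $k\equiv-1\pmod p$. So $a'\zeta$
generates $\gen{c_p\zeta^{-1}}$, and this group has order $p$. It follows that
$a'=c_p^{-1}=(ab)_p$.
\end{proof}

\begin{remark}
Isolation was used only in Step~2, and it cannot be dispensed with there. For
example, when $p\geq5$, the group $PSL_2(p)$ has an element $a$ of order $p$ and
an involution $b$ such that $ab$ has order $3$. Everything in
Section~\ref{S:three} applies to this pair. The critical radius $\beta_1$
exists, and $I$ contains a conjugate of $\gamma$, but $D$ does not centralize
that conjugate.
\end{remark}

\section{Counting $p$-regular elements}\label{S:counting}

In this section we derive Theorems~\ref{T:main}, \ref{T:center}, and
\ref{T:aut}. No more geometry is needed.

For a finite group $X$, set $\pi(X)=|X_{p'}|/|X|$. For a $p$-element $u\in X$,
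let $\Sec_X(u)$ be the set of elements of $X$ whose $p$-part is conjugate to
$u$. The elements with $p$-part equal to $u$ are the products $uy$ with
$y\in C_X(u)_{p'}$. Hence
\begin{equation}\label{E:sections}
\frac{|\Sec_X(u)|}{|X|}=\pi(C_X(u))\qquad\text{and}\qquad
\sum_u\pi(C_X(u))=1,
\end{equation}
where the sum is over representatives of the conjugacy classes of $p$-elements
of $X$.

\begin{proposition}\label{P:orderp}
Let $x$ be an isolated element of order $p$ in a finite group $G$. Then
$[x,g]\in O_{p'}(G)$ for all $g\in G$.
\end{proposition}
\begin{proof}
Set $H=C_G(x)$. By Theorem~\ref{T:product},
\begin{equation}\label{E:inclusion}
x^g\,G_{p'}\subseteq\Sec_G(x)\qquad\text{for each }g\in G.
\end{equation}
By \eqref{E:sections}, this implies that $\pi(G)\leq\pi(H)$. If $u$ is a
$p$-element of $H$, then $x$ is an isolated element of $C_G(u)$, with
centralizer $C_H(u)$ in that group. So the same argument gives
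\begin{equation}\label{E:ineq}
\pi(C_G(u))\leq\pi(C_H(u)).
\end{equation}

Let $u$ run over representatives of the classes of $p$-elements of $H$. By
Lemma~\ref{L:isolated}(a), these also represent the classes of $p$-elements of
$G$. So both sides of \eqref{E:ineq} sum to $1$, by \eqref{E:sections}, and
equality must hold for every $u$. Taking $u=1$, we get $\pi(G)=\pi(H)$. That is,
$|G_{p'}|=|\Sec_G(x)|$, and the inclusion \eqref{E:inclusion} is an equality for
every $g$.

It follows that each commutator $x^{-1}x^g$ lies in
\[
N=\{h\in G\mid hG_{p'}=G_{p'}\}.
\]
This is a normal subgroup of $G$. It is contained in $G_{p'}$ because
$1\in G_{p'}$. Therefore $N\leq O_{p'}(G)$.
\end{proof}

\begin{proposition}\label{P:general}
Let $x$ be an isolated $p$-element of a finite group $G$. Then the image of $x$
in $G/O_{p'}(G)$ is central.
\end{proposition}
\begin{proof}
We use induction on $|G|$. By Lemma~\ref{L:isolated}(c), we may assume that
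$O_{p'}(G)=1$, and we may also assume that $x\neq1$. Let $y\in\gen{x}$ have
order $p$. Then $y$ is isolated by Lemma~\ref{L:isolated}(b), so $y\in Z(G)$ by
Proposition~\ref{P:orderp}. Set $\bar G=G/\gen{y}$. By the Schur--Zassenhaus
theorem, the preimage of $O_{p'}(\bar G)$ is the direct product of $\gen{y}$ and
a $p'$-group. The latter is normal in $G$, and so $O_{p'}(\bar G)=1$. By
induction and Lemma~\ref{L:isolated}(c), $\bar x$ is central in $\bar G$. Hence
all conjugates of $x$ lie in the $p$-group $\gen{x}$. As $x$ is isolated, it is
central.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:center}]
The center of $G/O_{p'}(G)$ is a normal $p$-subgroup, so it lies in the image of
$S$. By Theorem~\ref{T:main} and its elementary converse, the quotient map takes
the set of isolated elements of $S$ bijectively onto this center.

A compatible family for $\Z_\F$ is determined by its value $z\in Z(S)$ at $S$.
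The elements $z$ that occur are those fixed by every morphism of $\F$ between
centric subgroups. By Alperin's fusion theorem \cite[Theorem~I.3.5]{AKO11},
these are exactly the isolated elements of $S$. This proves (a).

An isolated element of $S$ lies in $Z(S)\leq J(S)$, and so it is centralized by
$N_G(J(S))$. Conversely, a theorem of Glauberman states that when $p$ is odd,
each element of $S\cap Z(N_G(J(S)))$ is weakly closed in $S$ with respect to
$G$; see \cite{Gla68} and \cite[\S14]{Gla71}. This proves (b).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:aut}]
Let $\sigma$ be the automorphism. Form the semidirect product
$\hat G=G\gen{\sigma}$, which has Sylow $p$-subgroup
$\hat S=S\times\gen{\sigma}$ and satisfies $O_{p'}(\hat G)=1$. Set $J=J(\hat S)$
and $N=N_{\hat G}(J)$. Then $\sigma\in Z(\hat S)\leq Z(J)$. As in the norm
arguments of \cite{Gla71,GL16}, consider $y=\prod_g\sigma^g\in Z(J)$, where $g$
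runs over a right transversal to $\hat S$ in $N$. It is centralized by $N$, so
$y\in Z(\hat G)$ by Theorem~\ref{T:center}(b).

Since $\hat G/G$ is abelian, $y\equiv\sigma^{|N:\hat S|}$ modulo $G$, and the
exponent is prime to $p$. So some power of $y$ has the form $\sigma z^{-1}$ with
$z\in S$. Then $\sigma$ acts on $G$ as conjugation by $z$, and $z\in Z(S)$
because $\sigma$ centralizes $S$.
\end{proof}

\appendix

\section{Convexity and inertia}\label{A:radii}

We prove here Propositions~\ref{P:convex} and~\ref{P:decomp}. Both are special
cases of known results; see for example \cite[Chapters~9 and~11]{Ked10} and
\cite{Bal10} for the first. For finite covers the proofs are short, and we
include them so that the argument can be checked without that theory.

\begin{proof}[Proof of Proposition~\ref{P:convex}]
Each part comes from an inequality of the form
\begin{equation}\label{E:mean}
\varphi(\xi')\leq\sum_i m_i\,\varphi(\xi^{(i)}),\qquad m_i>0,\quad\sum_im_i=1,
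\end{equation}
for a function $\varphi$ on the Gauss points of $U$. In the three cases, we take
the following inequalities.
\begin{enumerate}
\item[(a)] The inequalities expressing convexity of
$s\mapsto\varphi(\xi(\alpha,e^s))$ on $[\log r_1,\log r_2]$.
\item[(b)] The inequality $\varphi(\xi(\alpha,r'))\leq\varphi(\xi(\alpha,r))$.
\item[(c)] For $0<\eps\leq\eps_0$, the inequality
$\varphi(\xi)\leq|\Sigma(U)|^{-1}\sum_{v\in\Sigma(U)}\varphi(\xi_v(\eps))$.
\end{enumerate}

Let $\alpha'\in K$. We check that $\varphi(\eta)=\log|z-\alpha'|_\eta$ satisfies
these inequalities, with equality when $\alpha'\notin U$. In cases (a) and (b)
this is immediate from the formula
$\varphi(\xi(\alpha,e^s))=\max\{s,\log|\alpha-\alpha'|\}$. In case (c), suppose
first that $|\alpha'|\leq r(\xi)$. Then $\varphi$ increases by $\eps$ in the
direction $\infty$, decreases by at most $\eps$ in the direction containing
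$\alpha'$, and is constant in the other directions. If $\alpha'\notin U$, then
the direction containing $\alpha'$ is in $\Sigma(U)$ and the decrease is exactly
$\eps$. Suppose next that $|\alpha'|>r(\xi)$. Then $\varphi$ is constant in the
finite directions and does not decrease in the direction $\infty$. If
$\alpha'\notin U$, it is constant there as well.

By factorization, \eqref{E:mean} holds for $\varphi(\eta)=\log|h|_\eta$ whenever
$h$ is a rational function without poles in $U$. By passage to uniform limits it
holds for all $h\in\O(U)$, and $|h|_{\xi(\alpha,r)}$ is continuous in $r$. By
\eqref{E:norm}, the same two statements hold for all $f\in B$. Now
\eqref{E:mean} is preserved under taking maxima and upper limits, so it holds
for the function $\rho^\infty$ of Lemma~\ref{L:taylor}.

Part (b) and the convexity in (a) now follow from Lemma~\ref{L:taylor}(a). In
(c), we have $\rho_Y(\xi)=\rho^\infty(\xi)$ by hypothesis, while
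$\rho^\infty\leq\rho_Y$ everywhere. Hence
\[
\sum_{v\in\Sigma(U)}\bigl(\rho_Y(\xi_v(\eps))-\rho_Y(\xi)\bigr)\geq0,
\]
and (c) follows on dividing by $\eps$ and letting $\eps$ tend to $0$.

It remains to prove the continuity in (a). A real-valued convex function on a
closed interval is upper semicontinuous. On the other hand, the two parts of
Lemma~\ref{L:taylor} give
\[
\rho_Y(\eta)=\max\Bigl\{-\log r(\eta),\ \sup_{j,\ n\geq1}\frac1n
\log\frac{|\partial^{[n]}f_j|_\eta}{|f_j|_\eta}\Bigr\}.
\]
So $s\mapsto\rho_Y(\xi(\alpha,e^s))$ is a supremum of continuous functions, and
it is also lower semicontinuous.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:decomp}]
Let $\H$ be the completion of $K(z)$ at $\xi$. For any standard neighborhood $U$
of $\xi$ contained in the given one, let $B_U$ be the algebra of $Y$ over $U$.
It embeds in $B_\xi=B_U\otimes_{\O(U)}\H$, which does not depend on $U$ and is a
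product of fields permuted transitively by $\Gamma$. Let $L$ be one of these
fields, $e$ the corresponding idempotent, and $D$ its stabilizer, so that
$D=\Gal(L/\H)$.

Since $K(z)$ is dense in $\H$, after shrinking $U$ to avoid finitely many poles
we can find $f\in B_U$ with $|f-e|_\xi<1$. Then $|f^2-f|_\xi<1$. The boundary
points of $U$ are the $\xi_v(\eps_0)$ for $v\in\Sigma(U)$. So by continuity,
after decreasing $\eps_0$, the supremum norm of $f^2-f$ is less than $1$. By
Hensel's lemma there is an idempotent $e_0\in B_U$ at distance less than $1$
from $f$. Two commuting idempotents at distance less than $1$ are equal, so $e_0=e$ in
$B_\xi$. The part $Y_0$ of $Y$ defined by $e_0$ is then a $D$-cover of $U$
satisfying (a).

Let $I$ be the inertia subgroup of $D$. It is normal in $D$, and $L^I/\H$ is
unramified. The quotient of $I$ by its normal Sylow $p$-subgroup is dual to a
quotient of $|L^\times|/|\H^\times|$ \cite[II.9]{Neu99}. Since
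$|\H^\times|=\mathbb{R}_{>0}$, it follows that $I$ is a $p$-group.

As $L^I/\H$ is unramified, $L^I\cong\H[X]/(\Phi)$ for a monic polynomial $\Phi$
over the valuation ring of $\H$ whose reduction is separable. Let $t$ be generic
for $\xi$, let $0<\lambda<r$, and let $A$ be the ring of analytic functions on
the closed disc $|z-t|\leq\lambda$ over $\Omega$. A rational function
$h\in K(z)$ has constant absolute value $|h|_\xi$ on $\Delta(t,r)$. So
restriction extends to an isometric embedding $\H\to A$, and by Cauchy's
estimate
\[
\|h-h(t)\|_A\leq|h|_\xi\,\lambda/r\qquad\text{for all }h\in\H.
\]
Over the closed disc, $Y_0/I$ has algebra $A[X]/(\Phi)$. The coefficients of
$\Phi$ differ from their values at $t$ by elements of norm less than $1$. The
polynomial obtained by evaluating them at $t$ has all its roots in the valuation
ring of $\Omega$, with distinct residues.By Hensel's lemma, each of these roots lifts to a root of $\Phi$ in $A$. Thus
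$Y_0/I$ splits over the closed disc. Since $\lambda<r$ was arbitrary, (b) holds.
\end{proof}

\section{Isolated elements}\label{A:groups}

The following well-known facts were used in Section~\ref{S:counting}.

\begin{lemma}\label{L:isolated}
Let $x$ be an isolated $p$-element of a finite group $G$, and set $H=C_G(x)$.
\begin{enumerate}
\item[(a)] $H$ contains a Sylow $p$-subgroup of $G$, and $p$-elements of $H$
that are conjugate in $G$ are conjugate in $H$.
\item[(b)] Each power of $x$ is isolated in $G$.
\item[(c)] If $N$ is normal in $G$, then $xN$ is isolated in $G/N$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $S$ be a Sylow $p$-subgroup of $G$ containing $x$. Then $x$ is its own
$S$-conjugacy class, so $S\leq H$. Suppose that $u$ and $u^g$ are $p$-elements
of $H$. Both $x$ and $x^g$ lie in $C_G(u^g)$, so there is $k\in C_G(u^g)$ such
that $\gen{x,x^{gk}}$ is a $p$-group. Then $x^{gk}=x$. Thus $gk\in H$ and
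$u^{gk}=u^g$, which proves (a).

If $y\in\gen{x}$ and $y^g\in S$, then $y^g$ is $H$-conjugate to $y$ by (a).
Since $y\in Z(H)$, we have $y^g=y$. This proves (b).

Finally, suppose that $x^g\in SN$. By Sylow's theorem in $SN$, there is $n\in N$
with $x^{gn}\in S$. Then $x^{gn}=x$, so $x^gN=xN$. This proves (c).
\end{proof}

\end{document}
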